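\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

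\begin{document}

\title{Derived equivalences for wall crossings of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_+$ and $X_-$ be Deligne--Mumford GIT quotients of a smooth complex variety by a reductive group, lying on the two sides of a crepant wall. We prove that they are derived equivalent if the stabilizers on the wall have rank at most two, with no symmetry assumption on the weights. The construction also applies to flips, to matrix factorizations and to the regular strongly coupled phases of $U(2)$ gauged linear sigma models.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the DK conjecture for variation of GIT quotients. We first fix the setting. The ground field is $\C$.

\subsection{Wall crossings and the DK conjecture.}
Let a reductive group $H$, possibly disconnected, act on a smooth variety $M$ which is projective over an affine variety. Let $\cL_0$ and $\cL$ be equivariant line bundles with $\cL_0$ ample. For small $\epsilon>0$ put
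\[ \X=[M^{ss}(\cL_0)/H],\qquad Y=M^{ss}(\cL_0)\git H,\qquad X_\pm=[M^{ss}(\cL_0\pm\epsilon\cL)/H]. \]
Let $z$ run through the points with closed orbit in $M^{ss}(\cL_0)$. The \emph{rank} of the wall crossing is the largest rank of a stabilizer $H_z$. We call the wall crossing \emph{monotone} if the character of $H_z^\circ$ on $\det T_zM$ is always a non-negative rational multiple of its character on $\cL_z$. It is \emph{crepant} if the former character is always trivial.

The conjecture of Bondal, Orlov and Kawamata \cite{BO,Ka} predicts that the two sides of a crepant wall crossing are derived equivalent. In rank one this follows from the theory of windows of Halpern-Leistner \cite{HL} and Ballard, Favero and Katzarkov \cite{BFK}, which goes back to \cite{HHP,Se}. For a torus one reduces to rank one by perturbing the linearization. A non-abelian stabilizer cannot in general be removed in this way. The general results in that case \cite{HLS,HL2}, which extend \cite{DS} and rely on \cite{SV}, need quasi-symmetry: the weights on every line must sum to zero.

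Without quasi-symmetry, windows have been found case by case. Examples are the Pfaffian--Grassmannian model \cite{ADS}, the flop used by Kemboi and Segal to prove Galkin's conjecture on lines in a cubic fourfold \cite{KS}, and the models of \cite{DHKR,KRS}. We remove the symmetry assumption in rank two.

\begin{thm}\label{Main}
Consider a monotone wall crossing of rank at most two such that $X_+$ and $X_-$ are Deligne--Mumford. There is a fully faithful $Y$-linear functor $D^b(X_-)\to D^b(X_+)$. If the wall crossing is crepant, it is an equivalence.
\end{thm}

The rank condition is automatic for $H=GL_2$, $SL_3$, $Sp_4$ or $G_2$. We do not treat non-abelian wall crossings of rank three or more, for which the conjecture remains open.

\subsection{Gauged linear sigma models.}
Let $V=\bigoplus_i\Sym^{a_i}\C^2\otimes\det^{b_i}$ be a representation of $GL_2$, and let $X_\pm$ be the semistable quotient stacks for $\det^{\pm1}$. A phase $X_\pm$ is called strongly coupled if it is not Deligne--Mumford. Put $\eta=\sum_i\lfloor(a_i+1)^2/4\rfloor$, and call the model regular if $\eta$ is odd. Following \cite{ADS,SV}, let $\cS_\pm\subset D^b(X_\pm)$ be generated by the bundles $\Sym^l\C^2\otimes\det^m$ with $l+1\le\eta/2$. For a Deligne--Mumford phase this is the whole category.

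Eager, Hori, Knapp and Romo \cite{EHKR} ask whether branes in non-abelian models can be transported between the phases through a window, and study several examples. We answer the categorical form of the question for the following models.

\begin{thm}\label{GLSM}
Assume that $\det V$ is trivial, and that $\eta$ is odd or both phases are Deligne--Mumford. There is a subcategory $\cW\subset D^b([V/GL_2])$ such that both restriction functors $\cW\to\cS_\pm$ are equivalences.
\end{thm}

We do not claim that $\cW$ is generated by vector bundles.

Both constructions are linear over the invariant functions and compatible with a commuting action of $\Gm$. Hence the equivalences pass to matrix factorizations of any non-zero invariant potential $W$ of weight one. Indeed, these form the singularity category of $[W^{-1}(0)/\Gm]$. This is the category of $\C[W]/(W)$-modules in $D^b([X_\pm/\Gm])$ modulo the thick subcategory generated by the free ones, and the same definition applies to $\cS_\pm$.

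\subsection{Structure of the paper.}
Section 2 states the results on windows that we use.

Section 3 collects elementary facts about algebras of covariants. Bounding their global dimension by Koszul complexes is the method of \v{S}penko and Van den Bergh \cite{SV}.

In section 4 we set up the linear problem and state its solution.

Section 5 contains the main new step. We find a half-infinite polygon of weights, built from the convex hull of two zonotopes, whose algebra of covariants has finite global dimension. Its edges are removed one at a time, some by resolving right modules and the others by resolving left modules.

In section 6 we obtain the windows from this polygon. Comparing two categories inside a half-infinite truncation by Gorenstein duality is an idea of Orlov \cite{Or}, applied to flips and flops by Yeung \cite{Ye}.

In section 7 we glue the local windows and prove theorem \ref{Main}.

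\section{The windows of Halpern-Leistner, Ballard, Favero and Katzarkov}

All functors are derived, $\Hom$ includes all cohomological degrees, and ``generated'' refers to thick subcategories. In a semiorthogonal decomposition there are no morphisms from right to left.

Let a reductive group $G$ act on a smooth quasi-projective variety $X$. Let $\lambda$ be a rational cocharacter with parabolic subgroup $P$, let $Z$ be a component of $X^\lambda$, and let $Z^+$ be the set of points $v$ with $\lim_{\tau\to0}\lambda(\tau)v\in Z$. If $G\times^PZ^+\to X$ is a closed embedding, its image is called a \emph{stratum}.

Consider closed subsets $\emptyset=S_{-1}\subset S_0\subset\dots\subset S_r=S$ such that $S_j\setminus S_{j-1}$ is a stratum in $X\setminus S_{j-1}$, with fixed locus $Z_j$. Weights on $Z_j$ are taken with respect to the cocharacter of this stratum. Let $n_j\ge0$ be the weight of the determinant of its conormal bundle.

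\begin{thm}[{\cite[Lemma 2.9, Theorems 2.10 and 3.29]{HL}}, see also \cite{BFK}]\label{Win}
Let $u_0,\dots,u_r\in\R$ and $F,F'\in D^b([X/G])$.
\begin{enumerate}
\item If the weights of $F^\vee\otimes F'$ on each $Z_j$ are less than $n_j$, then $\Hom(F,R\Gamma_SF')=0$.
\item There is a triangle $F^{>}\to F\to Q$ with $Q$ supported on $S$, such that on each $Z_j$ the weights of $F^>$ exceed $u_j$ and those of $Q$ are at most $u_j+n_j$.
\item Every object on $X\setminus S$ has an extension to $X$ whose weights on each $Z_j$ lie in $(u_j,u_j+n_j]$.
\end{enumerate}
\end{thm}

Here $R\Gamma_S$ is the local cohomology sheaf. Part (1) has the following special case.

\begin{cor}\label{Ray}
Let a torus act on a vector space $U$, and let $\lambda$ be a cocharacter whose weights on $U$ are positive with sum $n$. Restriction to $U\setminus0$ is fully faithful on the complexes whose $\lambda$-weights at $0$ lie in a fixed half-open interval of length $n$. In particular, a non-zero complex supported at $0$ has $\lambda$-weights at $0$ which differ by at least $n$.
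\end{cor}

\section{Algebras of covariants}

Let $G$ be a connected reductive group, $V$ a representation and $R=\C[V]^G$. Until section 7 all complexes are \emph{graded}. This means that they are also equivariant for a fixed torus of automorphisms of the $G$-module $V$ which contains the scalars. Grading shifts are suppressed, and $\Hom$ is summed over them.

Let $\cC$ be the bounded derived category of graded $G$-equivariant coherent sheaves on $V$. For an irreducible representation $\chi$ let $P_\chi$ be the trivial bundle with fibre $\chi$. Every $F\in\cC$ is represented by a minimal complex with terms $\cO_V\otimes H^i(F|_0)$. For a set $L$ of irreducible representations let $\cC_L$ be generated by the $P_\chi$ with $\chi\in L$. It consists of the $F$ for which all constituents of $F|_0$ lie in $L$. Put
\[ A_L=\bigoplus_{\chi,\psi\in L}\Hom(P_\chi,P_\psi),\qquad F_L=\bigoplus_{\chi\in L}\Hom(P_\chi,F). \]
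The functor $F\mapsto F_L$ from sheaves to graded right $A_L$-modules is exact. A submodule of $F_L$ comes from the subsheaf which it generates. So $F_L$ is Noetherian for coherent $F$, even when $L$ is infinite.

\begin{defin}
Let $d(L)$ be the supremum of the $i$ such that $\operatorname{Tor}^{A_L}_i$ is non-zero on some pair of graded simple modules. An inclusion $L\subset L'$ is \emph{resolvable} if the modules $(P_\chi)_L$ with $\chi\in L'$ have bounded projective dimension.
\end{defin}

A finite composition of resolvable inclusions is resolvable.

\begin{lemma}\label{Alg}
\begin{enumerate}
\item We have $d(L)=d(L^\vee)$, where $L^\vee$ is the set of duals.
\item If $d(L)<\infty$, every complex of $A_L$-modules with finitely generated total cohomology is represented by an object of $\cC_L$. Moreover $\cC_L$ is admissible in $\cC$.
\item Let $L\subset L'\subset L''$ with $L\subset L'$ resolvable and $d(L'')<\infty$. Suppose that the minimal $A_{L''}$-resolutions of the simple modules indexed by $L$ involve only projectives indexed by $L'$, as is automatic if $L'=L''$. Then $d(L)<\infty$.
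\item Suppose that for every $\chi\in L'\setminus L$ there is $E_\chi\in\cC_L^\perp$ such that $E_\chi|_0$ contains $\chi$ once and otherwise only elements of $L$. If the minimal complexes of the $E_\chi$ have bounded length, then $L\subset L'$ is resolvable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Dualizing identifies $A_{L^\vee}$ with $A_L^{op}$.

(2) Minimal resolutions show that $d(L)$ is the supremum of the projective dimensions of the simple left modules, and also of the simple right modules. The former bounds the length of the minimal resolution of any finitely generated right module. Such a resolution lifts to a complex of $P_\chi$. Applying this to $F_L$ gives the right adjoint of $\cC_L\subset\cC$. The left adjoint exists by (1).

(3) Restrict the resolutions to $A_L$.

(4) The complex $(E_\chi)_L$ is acyclic, and it is projective apart from one summand $(P_\chi)_L$ of one term. This bounds the projective dimension of that summand.
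\end{proof}

\section{Representations of groups of rank two}\label{Setup}

Let $G$ be connected reductive of rank two with a non-trivial character $\theta$. The group $G'=(\ker\theta)^\circ$ is $\Gm$, $SL_2$ or $PGL_2$. We assume that $G'$ acts non-trivially on $V$ and trivially on $\det V$.

Choose a maximal torus and a Borel subgroup $T\subset B$. Let $\alpha$ be the root of $B$, let $\mu$ be its coroot and put $\rho=\alpha/2$. If $G$ is a torus, put $\alpha=\rho=0$ and let $\mu$ generate the cocharacters of $G'$. Let $\nu$ be a central rational cocharacter with $\langle\theta,\nu\rangle=1$, and put $\lambda_s=\nu+s\mu$. We view a weight $\chi$ both as a point of the plane and as an affine function of $s$:
\[ \chi(s)=\langle\chi,\lambda_s\rangle=x(\chi)s+y(\chi). \]
The letter $w$ runs through the weights of $V$, with multiplicity. Put
\begin{gather*}
h_>=\tfrac12\sum_{x(w)>0}|w|,\qquad h_<=\tfrac12\sum_{x(w)<0}|w|,\qquad
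\sigma_>=\tfrac12\sum_{x(w)>0}w,\qquad \sigma_<=\tfrac12\sum_{x(w)<0}w,\\
\eta=\sum_{x(w)>0}x(w),\qquad \kappa=\sum_w y(w),\qquad \beta=\sum_{x(w)=0}\max(-y(w),0).
\end{gather*}
The first four are functions of $s$, and so is
\begin{equation}\label{n}
n=\sum_w\max(-w,0)=h_>+h_<-\sigma_>-\sigma_<+\beta.
\end{equation}
If $G$ is non-abelian then $h_>(-s)=h_<(s)$. If $G$ is a torus then $h_>-h_<$ takes opposite constant values near $\pm\infty$, and we choose $\nu$ so that $h_>(0)=h_<(0)$.

We use two conventions.

\emph{Tori.} If $G$ is a torus, every construction made for $s\ge0$, or for the left half of the plane, is also to be made with $\mu$ replaced by $-\mu$.

\emph{The dual problem.} Replace $\theta,\nu$ by $\theta^{-1},-\nu$, and for a torus also $\mu$ by $-\mu$. In the new coordinates the weights of $V$ are the $-w$, so $h_>$ and $h_<$ are exchanged. With the labels introduced below, the dual of an irreducible representation gets the coordinates which that representation had before.

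From now on the weights of a $B$-equivariant complex are shifted by $-\rho$, so that they lie in $\Lambda=X^*(T)-\rho$. Without further qualification they are the weights of the fibre at $0$. At a point fixed by $\lambda_t$ we speak of \emph{$t$-weights}. These are among the numbers $\psi(t)$ with $\psi$ a weight at $0$.

Let $\cO(\chi)$ be the line bundle of weight $\chi\in\Lambda$, and let $\Ind$ be induction from $B$ to $G$. We label irreducible representations by their shifted lowest weights. In the non-abelian case these are the $\chi\in\Lambda$ with $x(\chi)<0$, and $P_\chi=\Ind\cO(\chi)$ has weights $\chi+j\alpha$ with $0\le j<|x(\chi)|$. By the Borel--Weil--Bott theorem, $\Ind\cO(\chi)$ is zero if $x(\chi)=0$, and is a shift of the bundle labelled by the reflected weight if $x(\chi)>0$. A region of the plane stands for the set of irreducible representations whose labels it contains.

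Let $V^s$ be the sum of the weight spaces with $w(s)\ge0$, and $V^\infty$ the sum of those with $x(w)\ge0$. These are $B$-stable for $0\le s\le\infty$. By the Koszul resolution, the weights of $\cO_{V^s}(\chi)$ are obtained from $\chi$ by subtracting the sums of subsets of the weights of $V/V^s$. In particular the weights $\psi$ of $\cO_{V^\infty}(\chi)$ satisfy
\begin{equation}\label{Kos}
\psi\ge\chi-\sigma_<-h_<,\qquad x(\chi)\le x(\psi)\le x(\chi)+\eta,
\end{equation}
and $x(\psi)=x(\chi)$ occurs exactly once. Put $J_\chi=\Ind\cO_{V^\infty}(\chi)$. If all weights of $F\in\cC$ have $x\ge x(\chi)$, then
\begin{equation}\label{HomJ}
\Hom(F,J_\chi)=\Hom_T(F|_{V^\mu},\cO_{V^\mu}(\chi)),
\end{equation}
where $V^\mu$ is the fixed subspace. Indeed, the other coordinates on $V^\infty$ and the dual of the nilradical of $\operatorname{Lie}B$ have negative $\mu$-weights.

Let $\cM$ and $\cM^\circ$ be the categories $\cC_L$ of the strips $|x|\le\eta/2$ and $|x|<\eta/2$. The next lemma is a special case of the arguments in \cite{SV}.

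\begin{lemma}\label{Strip}
For $a\ge\eta/2$ the strip $|x|\le a$ has finite $d$. The category $\cC$ is generated by $\cM$ and the $J_\chi$.
\end{lemma}
\begin{proof}
Let $x(\chi)<-\eta/2$. By \eqref{Kos}, the other constituents of $J_\chi|_0$ have $|x|<|x(\chi)|$. This gives generation. By \eqref{HomJ} and lemma \ref{Alg}(4), the inclusion of the strip in any wider strip is resolvable. Now apply lemma \ref{Alg}(3) with $L''$ the whole plane, where the simple modules have Koszul resolutions.
\end{proof}

Grade $R'=\C[V]^{G'}$ by $\nu$-weight. The unstable locus $N_-$ for $\theta^{-1}$ is cut out by the elements of positive weight, and the unstable locus $N_+$ for $\theta$ by those of negative weight. Put $X_\pm=[(V\setminus N_\pm)/G]$, and let $\cS_\pm$ be generated by the restriction of $\cM$ to $X_\pm$.

A weight vector with $x=0$ and $\pm y>0$ has a closed $G'$-orbit. So it gives a point of $X_\pm$, and this point is fixed by $\mu$. If there is no such weight, then $V^\infty\subset N_\pm$, because the restriction of $R'$ to $V^\infty$ factors through $V^\mu$. Lemma \ref{Strip} then gives $\cS_\pm=D^b(X_\pm)$. This applies in particular if $X_\pm$ is Deligne--Mumford.

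\begin{thm}[The linear case]\label{Linear}
Assume that $\kappa\ge0$ and that one of the following holds.
\begin{enumerate}[(a)]
\item No weight of $V$ has $x=0$ and $y\ne0$.
\item No element of $\Lambda$ has $|x|=\eta/2$.
\end{enumerate}
Then there are subcategories $\cW_-\subset\cW_+$ of $\cM$ such that the restriction functors $\cW_\pm\to\cS_\pm$ are equivalences. If $\kappa=0$ then $\cW_-=\cW_+$.
\end{thm}

Forgetting the grading gives theorem \ref{GLSM}. To prove theorem \ref{Linear} we cut the strip across, in such a way that the upper part is admissible. Both windows will lie in this upper part.

\section{Half-strips}

Nothing in this section uses the hypotheses of theorem \ref{Linear}.

\subsection{An estimate for weights}
Fix rational numbers $0\le s_0\le s_1$. Put $t_0=s_0$, and let $t_1<\dots<t_r$ be the zeros in $(s_0,s_1]$ of the weights with $x(w)>0$. Put $S_j=V^{t_0}\cup\dots\cup V^{t_j}$ and $S=S_r$. Write $V_t^>$, resp. $V_t^<$, for the sum of the weight spaces with $w(t)=0$ and $x(w)>0$, resp. $x(w)<0$.

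For $j\ge1$ the set $S_j\setminus S_{j-1}$ consists of the vectors of $V^{t_j}$ with non-zero component in $V^>_{t_j}$. Hence the subsets $G\times^BS_j$ of $V\times G/B$ form a stratification as in section 2. Its cocharacters are the $\lambda_{t_j}$, and $n_j=n(t_j)$. So theorem \ref{Win} applies to $B$-equivariant complexes on $V$, with $Z_j=V^{\lambda_{t_j}}\setminus S_{j-1}$.

\begin{lemma}\label{Est}
Let $h_+$ and $h_-$ differ from $h_>$ and $h_<$, respectively, by affine functions. Assume that $h_+(s_0)=h_-(s_0)$, and that no element of $\Lambda$ agrees with $-h_+$ near $+\infty$. Let $E$ be a $B$-equivariant complex supported on $S$ whose weights on each $Z_j$ lie in
\[ [-h_+(t_j),\ n(t_j)-h_-(t_j)]. \]
Assume that the lower end is attained at most when $j=r\ge1$. Then every weight $\psi$ of $E$ satisfies
\[ \psi+h_->0\ \text{ on }(-\infty,s_0],\qquad \psi+h_+>0\ \text{ on }[s_0,\infty), \]
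except that the second function may vanish at $t_r$ if the lower end is attained there. Both functions are unbounded on these half-lines.
\end{lemma}
\begin{proof}
We may assume $E\ne0$. Let $e_-(s)$ and $e_+(s)$ be the minimum and the maximum of $\psi(s)$ over the weights of $E$. We say that a piecewise affine function bends up or down at $t$ if its slope increases or decreases there.

The slope of $h_>$ increases at $t$ by the sum of the $\mu$-weights of $V_t^>$. Consider the direct summand of $E|_{V^>_t}$ of $t$-weight $e_-(t)$. The slope of $e_-$ drops at $t$ by the diameter of the set of its $\mu$-weights at $0$. So if $e_-+h_>$ bends up at $t$, corollary \ref{Ray} shows that $e_-(t)$ is a $t$-weight of $E$ at a non-zero point of $V^>_t$. The same holds for $e_+(t)$ if $e_+-h_>$ bends down at $t$, and both statements hold with $<$ in place of $>$.

For $t>s_0$, a non-zero point of $V_t^>$ lies in $S$ only if $t$ is some $t_j$, and then it lies in $Z_j$. For $t<s_0$, no non-zero point of $V^<_t$ lies in $S$. Using \eqref{n} we obtain four statements.
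\begin{enumerate}[(i)]
\item The function $f_1=e_-+h_+$ is positive at $s_0$ and at every $t>s_0$ where it bends up, except that it may vanish at $t_r$ as in the statement.
\item The function $f_2=e_+-n+h_-$ is non-positive at $s_0$ and at every $t>s_0$ where it bends down.
\item The function $f_3=e_-+h_-$ is concave on $(-\infty,s_0]$ and positive at $s_0$.
\item The function $f_4=e_+-n+h_+$ is convex on $(-\infty,s_0]$ and non-positive at $s_0$.
\end{enumerate}
Let $\ell_1,\ell_2$ be the affine functions which agree with $f_1,f_2$ near $+\infty$. Let $\ell_3,\ell_4$ be those which agree with $f_3,f_4$ near $-\infty$. Among the weights of $E$ with minimal $x$ let $\psi_1$ be the lowest and $\psi_2$ the highest. Define $\psi_3,\psi_4$ in the same way for maximal $x$. Then \eqref{n} gives
\[ \ell_4-\ell_1=\psi_2-\psi_1-\beta,\qquad \ell_2-\ell_3=\psi_4-\psi_3-\beta. \]
Both constants are non-negative. To see this, restrict $E$ to the sum of the weight spaces with $x=0$ and $y<0$. This space meets $S$ only in $0$, so corollary \ref{Ray} applies to each $\mu$-isotypic summand.

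By (iv) we have $\ell_1(s_0)\le\ell_4(s_0)\le0$. Let $t$ be the smallest point of $[s_0,\infty)$ where $f_1-\ell_1$ is minimal. Then $f_1(t)\le\ell_1(t)$, so $t>s_0$. Hence $f_1$ bends up at $t$, and $\ell_1(t)\ge0$ by (i). Since $\ell_1\ne0$ by hypothesis, its slope is positive. Therefore $f_1$ tends to $+\infty$. The first and the last point where it attains its minimum on $[s_0,\infty)$ are covered by (i), which proves the claim about $h_+$.

By (iii) we have $\ell_3(s_0)>0$. Let $t$ be the smallest point of $[s_0,\infty)$ where $f_2-\ell_2$ is maximal. By (ii),
\[ \ell_3(t)\le\ell_2(t)\le f_2(t)\le0. \]
So $\ell_3$ has negative slope. By concavity $f_3$ is decreasing and unbounded on $(-\infty,s_0]$, which proves the claim about $h_-$.
\end{proof}

\subsection{Finite global dimension}
For $p,q\ge0$ and $c\in\R$ put
\begin{gather*}
h=\max(h_>+ps,\ h_<+qs,\ h_<-ps,\ h_>-qs)-c,\\
\Pi(p,q,c)=\{\chi\mid \chi+h\ge0\text{ on }\R\}.
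\end{gather*}
For $s\ge0$ only the first two terms matter. The region is a convex polygon which is unbounded upwards, with vertical sides at $|x|=\eta/2+\max(p,q)$. It is symmetric if $G$ is non-abelian. Its \emph{edge} $s_1$ consists of the points with $\chi(s_1)+h(s_1)=0$. A point is interior if $\chi+h$ is positive and tends to $+\infty$ at both ends. Passing to the dual problem exchanges $p$ and $q$.

\begin{prop}\label{Edge}
Let $p,q$ be rational and put $h_+=h_>+ps-c$. Assume that no element of $\Lambda$ agrees with $-h$ or with $-h_+$ on an interval. Let $\chi$ be an irreducible representation on an edge $s_1\ge0$ such that $h=h_+$ just to the right of $s_1$. If $s_1=0$, assume also that $h=h_<-ps-c$ just to the left of $0$. Then there is $E_\chi\in\cC$ with the following properties.
\begin{enumerate}
\item The fibre $E_\chi|_0$ contains $\chi$ once, and otherwise only interior points of $\Pi(p,q,c)$.
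\item We have $\Hom(P_{\chi'},E_\chi)=0$ whenever $\chi'+h>0$ on $[0,s_1]$.
\end{enumerate}
\end{prop}
\begin{proof}
The function $\chi+h$ vanishes only at $s_1$, so $h$ bends there. Let $s_0\ge0$ be minimal with $h=h_+$ on $[s_0,s_1]$. Both numbers are rational. Put $h_-=h_<+qs-c$ if $s_0>0$, and $h_-=h_<-ps-c$ if $s_0=0$. Then $h_\pm\le h$ and $h_+(s_0)=h_-(s_0)$. We construct a $B$-equivariant complex $E$ whose weights are as in (1), and put $E_\chi=\Ind E$.

If $s_0=s_1$ take $E=\cO_{V^{s_1}}(\chi)$. The minimum of its weights is
\[ e_-=\chi-\sum_{w(s_1)<0}\max(w,0). \]
So $e_-+h_+$ is affine on $[s_1,\infty)$, and $e_-+h_-$ is affine on $(-\infty,s_1]$. Near $s_1$ they agree with $\chi+h$. Hence they are unbounded, and positive away from $s_1$. At $s_1$ the minimum is attained only by $\chi$.

If $s_0<s_1$ then $h_>$ bends at $s_1$, so $s_1=t_r$. Restrict $\cO_{V^{s_1}}(\chi)$ to $V\setminus S_{r-1}$, and let $E$ be its extension given by theorem \ref{Win}(3) for $u_j=-h(t_j)$. It is supported on $S$, and its weights on $Z_r$ lie in $[-h(s_1),n(s_1)-h(s_1)]$. By lemma \ref{Est}, every weight of $E$ is interior or lies in the relative interior of the edge $s_1$.

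The weights on this edge are those of the summand $E'$ of $E|_{V^>_{s_1}}$ of $s_1$-weight $-h(s_1)$. Away from $0$ we have $E'\simeq\cO(\chi)$. The horizontal length of the edge is the sum of the $\mu$-weights of $V^>_{s_1}$. So $E'\simeq\cO(\chi)$ everywhere by corollary \ref{Ray}. This proves (1).

In both cases the weights of $E$ on $Z_j$ are at most $n(t_j)-h(t_j)$, while those of $P_{\chi'}$ are at least $\chi'(t_j)>-h(t_j)$. Now (2) follows from theorem \ref{Win}(1) and adjunction.
\end{proof}

Let $t$ run through $0$, the zeros of the non-constant weights of $V$, and the boundary points of the set $\{h_>=h_<\}$. The numbers $\frac14\chi(t)$ with $\chi\in X^*(T)+\Z\rho$ generate a discrete subgroup $\Xi\subset\Q$. From now on we fix $c\in\Q\setminus\Xi$ and put $\Pi=\Pi(0,0,c)$.

\begin{thm}\label{Gldim}
We have $d(\Pi)<\infty$.
\end{thm}
\begin{proof}
Choose a rational $p_0\notin\frac12\Z$ so large that the maximum defining $\Pi(p_0,0,c')$ is attained by $h_>+p_0s$ for $s\ge0$ and by $h_<-p_0s$ for $s\le0$. The slopes of these functions are not integers, so proposition \ref{Edge} applies to every edge, for every $c'$. We can thus remove the boundary points edge by edge, in order of increasing $|s_1|$, and each removal is resolvable by lemma \ref{Alg}(4). It follows that $\Pi(p_0,0,c)\subset\Pi(p_0,0,c')$ is resolvable for $c'<c$.

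Let $L''$ be the strip $|x|\le\eta/2+p_0$. It has finite $d$ by lemma \ref{Strip}, and finitely many orbits under twisting by $\theta$. So lemma \ref{Alg}(3) applies for $c'\ll0$ and gives $d(\Pi(p_0,0,c))<\infty$.

Now decrease $p$ from $p_0$ to $0$. Suppose that $p>0$ and that $\chi\in\Lambda$ lies on the boundary of $\Pi(p,0,c)$. We claim that $p$ is rational and that $\chi\notin\Pi(p',0,c)$ for $p'<p$. This is clear on a vertical side. Otherwise $\chi$ lies on an edge $s_1$, which is non-zero since $c\notin\Xi$. We may assume $s_1>0$.

Put $g=\chi+h_<-c$. If $g(s_1)<0$, then $h_>$ bends at $s_1$. If $g(s_1)=0$, then $c\notin\Xi$ shows that $g$ is affine near $s_1$ and changes sign there. In both cases $s_1$ is rational, $g$ is negative at points arbitrarily close to $s_1$, and $\chi+h_>+ps-c$ vanishes at $s_1$. This proves the claim.

For $y\gg0$ membership in $\Pi(p,0,c)$ depends only on $x$. So the set of representations changes finitely many times, and each change removes exactly the boundary points. It remains to see that this keeps $d$ finite.

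We first remove the vertical sides, working in the dual problem, where the region is $\Pi(0,p,c)$. For $\chi$ on its left side, $\chi-\sigma_<+ps-c$ is a positive constant. By \eqref{Kos} all other constituents of $J_\chi|_0$ are interior, so the removal is resolvable by \eqref{HomJ}.

Then we remove the edges in order of increasing $|s_1|$. Just to the right of $s_1>0$ we have $h=h_>+ps-c$ or $h=h_<-c$. Since $c\notin\Xi$, proposition \ref{Edge} applies to the given problem in the first case and to the dual problem in the second. Each step preserves finiteness of $d$ by parts (1), (3) and (4) of lemma \ref{Alg}.
\end{proof}

\subsection{Centering the cut}
The polygon $\Pi$ bounds $t$-weights from below by $c-\max(h_>,h_<)(t)$. This bound is not determined by the action of $\lambda_t$ alone, so it is not suitable for gluing. We therefore raise it to
\[ u(t)=c-\tfrac12\bigl(h_>(t)+h_<(t)\bigr) \]
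on certain loci. Let $Z(t)$ be the set of vectors in $V^{\lambda_t}$ with non-zero component in $V_t^>$ if $h_>(t)>h_<(t)$, and with non-zero component in $V^<_t$ if $h_>(t)<h_<(t)$. If $h_>(t)=h_<(t)$ put $Z(t)=\emptyset$. Consider the condition
\[ (*_t)\qquad \text{all $t$-weights on $Z(t)$ exceed $u(t)$.} \]

\begin{defin}
Let $\cD\subset\cC_\Pi$ consist of the objects which satisfy $(*_t)$ for all $t>0$, or for all $t$ if $G$ is a torus.
\end{defin}

The corresponding category of the dual problem is $\cD^\vee$. Only finitely many $Z(t)$ are non-empty, so $\cD$ contains all but finitely many of the $P_\chi$ with $\chi\in\Pi$.

\begin{lemma}\label{Mackey}
Let $G$ be non-abelian, let $Q$ be a $B$-equivariant complex, and let $C$ be the fibre of the counit $\Ind Q\to Q$. Let $t>0$, let $v\in V^{\lambda_t}$, and let $v'$ be its image under a representative of the Weyl reflection. If the $t$-weights of $Q_v$ are at least $a$ and the $(-t)$-weights of $Q_{v'}$ are at least $b$, then the $t$-weights of $C_v$ are at least $\min(a+2t,b)$.
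\end{lemma}
\begin{proof}
The complex $C_v$ is the cohomology on $\{v\}\times G/B$ of the complex defined by $Q$, twisted by the ideal of the base point. It is built from the sections over the affine chart around the base point and the local cohomology at the other $T$-fixed point. The ideal on the chart and the local cohomology of $\cO$ both have characters $\alpha,2\alpha,\dots$. So the two contributions have shifted weights at least $a+\alpha(t)$ and $b+\rho(-t)+\alpha(t)-\rho(t)=b$.
\end{proof}

The reflection takes $Z(t)$ to $Z(-t)$, and $u(-t)=u(t)$. So if $Q$ satisfies $(*_t)$ and $(*_{-t})$, then $\Ind Q$ satisfies $(*_t)$.

\begin{prop}\label{Center}
There is a semiorthogonal decomposition $\cC_\Pi=\langle\cE,\cD,\cE'\rangle$, and $\cD$ is admissible in $\cC$.
\end{prop}
\begin{proof}
Put $h_+=h_>-c$ and $h_-=h_<-c$. Let $I$ be a component of $\{s>0\mid h_>(s)>h_<(s)\}$, with left end $s_0$. Take the stratification in which $t_1,\dots,t_r$ are all the zeros in $I$ of weights with $x(w)>0$. Then $Z_j=Z(t_j)$ for $j\ge1$.

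For $F\in\cC_\Pi$ form the $B$-equivariant triangle $F^>\to F\to Q$ of theorem \ref{Win}(2) with $u_j=u(t_j)$. We have $-h_+(t_j)\le u_j\le-h_-(t_j)$, and the weights of $F$ on $Z_j$ exceed $-h_+(t_j)$ because $c\notin\Xi$. So lemma \ref{Est} applies to $Q$, with strict inequalities. In particular $\Ind Q\in\cC_\Pi$.

The complex $Q$ satisfies $(*_t)$ for every real $t\notin I$. Indeed, for $t>s_0$ either $Z(t)$ misses $S$, or $h_>(t)<h_<(t)$ and then $-h_+(t)>u(t)$. For $t<s_0$ either $Z(t)$ misses $S$, or $h_>(t)>h_<(t)$ and then $-h_-(t)>u(t)$. Hence $\Ind Q$ satisfies all the conditions defining $\cD$ with $t\notin I$.

Let $F_1$ be the fibre of $F\to\Ind Q$. For a torus $F_1=F^>$. Otherwise there is a triangle $F_1\to F^>\to C$. By lemma \ref{Mackey}, any weight of $F_1$ on $Z_j$ which violates $(*_{t_j})$ is at least $2t_j$ larger than the smallest weight of $F$ there. So after finitely many repetitions we reach an object which satisfies $(*_t)$ for all $t\in I$. By theorem \ref{Win}(1), such an object of $\cC_\Pi$ has no morphisms to any of the $\Ind Q$ attached to $I$.

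Do this for all components in turn, and let $\cE$ be generated by all the $\Ind Q$. We obtain $\cC_\Pi=\langle\cE,\cD_1\rangle$, where $\cD_1$ is defined by the conditions belonging to these components. The dual problem gives $\cC_\Pi=\langle\cD_2,\cE'\rangle$, where $\cD_2$ is defined by the remaining conditions and $\cE'\subset\cD_1$. Hence $\cD_1=\langle\cD,\cE'\rangle$.

For admissibility we use the argument of Bondal and Kapranov \cite{BK}. Let $\mathrm{pr}:\cC_\Pi\to\cD$ be the projection and let $F\in\cC$. The $A_\Pi$-module $\Hom(\mathrm{pr}(-),F)$ agrees with $\Hom(-,F)$ on a cofinite set of the $P_\chi$, and its other values are finite over $R$. So its cohomology is finitely generated. By theorem \ref{Gldim} it is represented by some $F'\in\cC_\Pi$. As $F'$ is right orthogonal to $\cE'$, it lies in $\langle\cE,\cD\rangle$. Therefore $\mathrm{pr}(F')$ represents $\Hom(-,F)$ on $\cD$. The left adjoint comes from the dual problem.
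\end{proof}

\section{Duality}

For $F\in\cC$ put $\pi_*F=R\Gamma(V,F)^{G'}$. This is a complex of graded $R'$-modules with finitely generated cohomology.

Write $R'$ as a quotient of a polynomial ring $A$ on homogeneous variables of positive degree. Let $\mathfrak a_>$ and $\mathfrak a_<$ be the ideals generated by the variables of positive and of negative $\nu$-weight. Let $A^0$ be the polynomial ring on the other variables. The local cohomology $R\Gamma_{\mathfrak a_>}A$ is concentrated in one degree. Its weight spaces are free of finite rank over $A^0$, and they vanish in large weight. The residue pairing identifies their duals with the opposite weight spaces of $R\Gamma_{\mathfrak a_<}\omega_A$.

Taking finite free resolutions we get the following for any complex $N$ of graded $A$-modules with finitely generated cohomology. The weight spaces $(R\Gamma_{\mathfrak a_>}N)_k$ are perfect over $A^0$ and vanish for $k\gg0$, and
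\begin{equation}\label{Res}
(R\Gamma_{\mathfrak a_>}N)_0=0\iff\bigl(R\Gamma_{\mathfrak a_<}\Hom_A(N,\omega_A)\bigr)_0=0.
\end{equation}

\begin{defin}\label{DefW}
The windows are
\begin{align*}
\cW_-&=\{F\in\cD\mid\Hom(D,R\Gamma_{N_-}F)=0\text{ for all }D\in\cD\},\\
\cW_+&=\{F\in\cD\mid\Hom(F,R\Gamma_{N_+}D)=0\text{ for all }D\in\cD\}.
\end{align*}
\end{defin}

The windows of the dual problem are $\cW_+^\vee$ and $\cW_-^\vee$, in this order.

\begin{prop}\label{Equiv}
The restriction functors $\cW_\pm\to\cS_\pm$ are equivalences.
\end{prop}
\begin{proof}
It suffices to treat $\cW_-$. Full faithfulness holds by definition.

Suppose that $E\in\cM$ receives no morphisms from the $P_\chi\in\cM$ with $y(\chi)\gg0$. Then $E$ is supported on $N_-$. Indeed, if $f\in R'$ has character $\psi$ with $y(\psi)>0$, then $f^k:E\otimes\psi^k\to E$ vanishes for large $k$. In particular every object of $\cM$ has the same restriction to $X_-$ as its image $F$ under the right adjoint of $\cD\subset\cC$.

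The complexes $\Hom(P_\chi,R\Gamma_{N_-}F)$ with $\chi\in\Pi$ are weight spaces of the finitely many complexes $R\Gamma_{\mathfrak a_>}\pi_*(P_{\chi_0}^\vee\otimes F)$, where $\chi_0$ runs through the strip modulo $\theta$. So they have finite cohomology over $R$, and almost all of them vanish. By theorem \ref{Gldim} and proposition \ref{Center} there is $E\in\cD$ with a morphism $E\to R\Gamma_{N_-}F$ which induces an isomorphism on $\Hom(\cD,-)$. By the previous paragraph $E$ is supported on $N_-$. Hence the cone of $E\to F$ lies in $\cW_-$ and has the same restriction as $F$.
\end{proof}

The next lemma is a form of the Cohen--Macaulay property of modules of covariants. The proof follows Van den Bergh \cite{VdB}. We give it because we make no genericity assumption on $V$.

\begin{lemma}\label{Gor}
Let $K=D^\vee\otimes F$ with $D\in\cM$ and $F\in\cM^\circ$. Then $\Hom_A(\pi_*K,\omega_A)$ is a shift of $\pi_*(K^\vee\otimes\omega_V)$.
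\end{lemma}
\begin{proof}
Let $\cN$ be the null cone of $G'$. By local duality for $A$ and for $\C[V]$, it suffices to show that
\[ \pi_*R\Gamma_\cN K\simeq\pi_*R\Gamma_0K[\dim G']. \]
Let $V_>$ and $V_<$ be the sums of the weight spaces with $x>0$ and with $x<0$. In this proof weights are not shifted. The $\mu$-weights of the local cohomology of $\C[V]$ along $V_>$ are at most $-\eta$.

If $G$ is a torus, the $\mu$-weights of $K|_0$ have absolute value less than $\eta$. So the local cohomology of $K$ along $V_>$ and along $V_<$ has no invariants. The claim follows from the Mayer--Vietoris triangle for $\cN=V_>\cup V_<$.

Otherwise let $\varphi:V\times G/B\to V$ be the projection, and put
\[ \tilde\cN=G\times^BV_>,\qquad I=\varphi_*R\Gamma_{\tilde\cN}(\Omega^\bullet_\varphi)[2]. \]
The relative de Rham differential is $\cO_V$-linear, and there is an equivariant trace map $I\to R\Gamma_\cN\cO_V$. Under the Riemann--Hilbert correspondence it is the trace map of the topological dualizing complexes of $\tilde\cN$ and $\cN$. The proper map $\tilde\cN\to\cN$ is bijective away from $0$ by the Bruhat decomposition, so the cone of the trace is supported at $0$. We may therefore compute the cone after applying $R\Gamma_0$. Since
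\[ R\Gamma_0I=R\Gamma_0\cO_V\otimes H^*(\mathbb P^1)[2], \]
it is $R\Gamma_0\cO_V[3]$.

Finally, $\pi_*(I\otimes K)$ is built from the cohomology of $B\cap G'$ with coefficients in the local cohomology of $K$ and of $K\otimes\alpha$ along $V_>$. The $\mu$-weights of $K|_0$ are less than $\eta-2$. So all these coefficients have negative weights, and $\pi_*(I\otimes K)=0$.
\end{proof}

\begin{lemma}\label{Open}
Under the hypotheses of theorem \ref{Linear} we have $\cW_-\subset\cM^\circ$.
\end{lemma}
\begin{proof}
In case (b) we have $\cM=\cM^\circ$. In case (a) the torus $T$ acts trivially on $V^\mu$, and $y(\sigma_>)=y(\sigma_<)=\kappa/4$. The points of $\Lambda$ on the vertical sides of $\Pi$ therefore have $y>c-\kappa/4$.

Suppose that $F\in\cW_-$ is not in $\cM^\circ$. Then $F^\vee$ has a weight $\chi$ with $x(\chi)=-\eta/2$ and $y(\chi)<\kappa/4-c$. By \eqref{HomJ} we have $\Hom(F^\vee,J_\chi)\ne0$. By Grothendieck duality $J_\chi^\vee$ is a shift of $J_{\chi'}$ with $\chi'=2\sigma_<-\chi$. So $\Hom(J_{\chi'},F)\ne0$.

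The constant $\chi'-\sigma_<-c$ is positive. By \eqref{Kos} the weights of $\cO_{V^\infty}(\chi')$ satisfy $\psi>c-h_<$, so they lie in $\Pi$. This inequality also gives $(*_t)$ where $h_>(t)>h_<(t)$. For all other $t$ the set $Z(t)$ misses $V^\infty$. Hence $J_{\chi'}\in\cD$ by lemma \ref{Mackey}. But $J_{\chi'}$ is supported on $N_-$, so $\Hom(J_{\chi'},F)=\Hom(J_{\chi'},R\Gamma_{N_-}F)=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{Linear}]
Let $F\in\cW_-$ and $D\in\cD$. Since $\kappa\ge0$ we have $D\otimes\det V\in\cD$. Put $K=(D\otimes\det V)^\vee\otimes F$. Then $(R\Gamma_{\mathfrak a_>}\pi_*K)_0=0$ and $K^\vee\otimes\omega_V=F^\vee\otimes D$. Lemmas \ref{Open} and \ref{Gor} together with \eqref{Res} give $\Hom(F,R\Gamma_{N_+}D)=0$. Thus $\cW_-\subset\cW_+$. If $\kappa=0$, the dual problem gives the opposite inclusion. The rest is proposition \ref{Equiv}.
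\end{proof}

\section{Gluing}

\subsection{Positive complexes}
We return to the setting of theorem \ref{Main}. We may assume that $X_+$ or $X_-$ is non-empty, so that the generic stabilizer is finite.

Let $z$ have closed orbit. Let $V$ be the normal space to the orbit, put $G=H_z^\circ$, and let $\theta$ be the character on $\cL_z$. By Luna's theorem \cite{Lu1}, $\X$ and $[V/H_z]$ become isomorphic over a common affine \'etale neighbourhood of the corresponding points of $Y$ and $V\git H_z$. After shrinking it, $\cL$ corresponds to $\theta$, and $X_\pm$ corresponds to the semistable locus for $\theta^{\pm1}$.

Since $X_\pm$ are Deligne--Mumford, $\theta$ is non-trivial on $G$ if $G\neq1$. The characters of $G$ on $\det V$ and on $\det T_zM$ agree. If $G$ has rank two, we are thus in case (a) of theorem \ref{Linear}. There are finitely many types of triples $(G,V,\theta)$, and we fix one $c\in\Q$ outside all their groups $\Xi$.

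If $G=\Gm$, normalize the weights so that $\theta$ has weight one, and put
\[ u=c-\tfrac14\sum_w|w|,\qquad n_\pm=\sum_{\pm w>0}|w|. \]
Let $\Pi$ be the set of weights greater than $u$. Put $\cD=\cC_\Pi$ and $\cE=\cE'=0$. By theorem \ref{Win} the category $\cD$ is right admissible. Moreover the windows of definition \ref{DefW} are given by the intervals $(u,u+n_\pm]$, and they are equivalent to $D^b(X_\pm)$. As $n_+-n_-=\kappa\ge0$, the conclusion of theorem \ref{Linear} holds here too. If $G=1$, take $\cD=\cW_\pm=\cC$.

\begin{defin}\label{Pos}
A perfect complex $F$ on $\X$ is \emph{positive} if the following holds at every closed orbit.
\begin{enumerate}
\item If $G$ has rank one, the weights of $F_z$ exceed $u$.
\item If $G$ has rank two, the constituents of $F_z$ lie in $\Pi$, and the inequalities $(*_t)$ defining $\cD$ hold at the points of $Z(t)$ in the null cone of $G$. We call these the \emph{test points}.
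\end{enumerate}
\end{defin}

This does not depend on the slice. Indeed, up to the centralizer of $\lambda_t$, the test points are the $\lambda_t$-fixed points outside $Hz$ which flow to $z$ under $\mu^{\pm1}$, where the sign is that of $h_>(t)-h_<(t)$. The definition also applies to $[V/G]$ and to smooth base changes over the quotient. Positivity can be checked on a finite \'etale cover.

\begin{lemma}\label{Local}
Let $Y'$ be affine and smooth over $V\git G$. A perfect complex on $[V/G]\times_{V\git G}Y'$ is positive if and only if it lies in the subcategory generated by the pull-back of $\cD$.
\end{lemma}
\begin{proof}
We check two claims at each closed orbit $Gv\subset V$.
\begin{enumerate}[(A)]
\item The objects of $\cD$ satisfy definition \ref{Pos} at $v$.
\item Every irreducible representation of $G_v$ which that definition allows in the fibre at $v$ occurs in $P_\chi|_v$ for some $\chi\in\Pi$.
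\end{enumerate}
Both are clear if $G_v=G$. If $G_v$ is finite, then $v\notin N_-$, and (B) holds because $\cD$ generates $D^b(X_-)$. In the remaining cases $G$ has rank two. Put $h=\max(h_>,h_<)-c$.

Suppose that $G_v$ has rank one. Since $V^\mu=V^T$, we may assume that $v$ is fixed by $\lambda_t$ with $t\ge0$. The slice at $v$ differs from $V$ by the roots and by trivial weights, so condition (1) says that the shifted $t$-weights exceed $u(t)$. If $h_>(t)=h_<(t)$, this holds on all of $\cC_\Pi$. Otherwise $v\in Z(t)$, since $v$ has non-zero components in both $V^>_t$ and $V_t^<$. This proves (A).

For (B), assume first that $t>0$ or $G=T$. Then $G_v\subset T$. Lift the given character to $\chi\in\Lambda$, so that $\chi(t)>u(t)\ge-h(t)$. The slope of $h$ increases at $t$ by at least $|x(w)|$ for some non-zero weight $w$ occurring in $v$. After adding a multiple of $w$ we have $h'(t^-)<-x(\chi)\le h'(t^+)$. Then $\chi$ labels an irreducible representation, and $\chi\in\Pi$ because $\chi+h$ is minimal at $t$.

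If instead $t=0$ and $G$ is non-abelian, let $\eta_0$ be the number $\eta$ of the representation $V^\nu$. The point $v$ is $G'$-stable. By lemma \ref{Strip} for $V^\nu$, every irreducible representation of $G_v$ occurs in some $P_\chi$ with $|x(\chi)|\le\eta_0/2$. Since $h'(0^+)\ge\eta_0/2$, this gives (B).

Suppose finally that $G$ is non-abelian and $G_v^\circ=T$. Passing to the slice subtracts $|s|$ from $h_>$ and from $h_<$, which compensates exactly for the shift by $\rho$. So the characters of $T$ allowed at $v$ are those which occur in the $P_\chi$ with $\chi\in\Pi$, and the inequalities at the test points are instances of $(*_t)$. This proves (A) and (B), except for the characters of $G_v=N_G(T)$ which are trivial on $\mu$ and non-trivial on $G_v\cap G'$. These occur in $P_\chi$ with $x(\chi)=-3$. But $G_v=N_G(T)$ forces $V^\nu$ to contain $\Sym^{4k}\C^2$ for some $k\ge1$. Hence $h'(0^+)\ge\eta_0/2\ge3$, and again $\chi\in\Pi$.

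Claim (A) gives one implication. For the other, let $F$ be positive. The decomposition $\cC=\langle\cC_\Pi^\perp,\cE,\cD,\cE'\rangle$ induces one over $Y'$ by flat base change. Let $F'$ be the first component of $F$. By (B), its fibre at any closed orbit contains only representations which occur in the $P_\chi$ with $\chi\in\Pi$. If $F'\neq0$, its top cohomology sheaf has a non-zero fibre at some closed orbit. By reductivity this sheaf then receives a non-zero map from such a $P_\chi$, which is impossible. So $F'=0$.

Every point of $Z(t)$ either has closed orbit and a stabilizer of rank one, or is a test point for a closed orbit through $V^T$. Here we use that a point of $V^{\lambda_t}$ with $t\ne0$ has closed $G$-orbit if it has closed $T$-orbit \cite{Lu2}. So $F$ satisfies the conditions $(*_t)$ on the whole pull-back of each $Z(t)$. By theorem \ref{Win}(1) it is left orthogonal to $\cE$ and right orthogonal to $\cE'$, as in the proof of proposition \ref{Center}. Hence it lies in the component generated by $\cD$.
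\end{proof}

\subsection{The global windows}
For $Y'$ smooth over $Y$ we define categories $\cW_\pm(Y')$ of positive complexes on $\X\times_YY'$. They are given by the vanishing conditions of definition \ref{DefW}, with $N_\pm$ the complement of $X_\pm$. The conditions are imposed over every affine scheme smooth over $Y'$, against all positive complexes $D$ there. They are local in the smooth topology of $Y$, so the $\cW_\pm$ are sheaves of dg-categories. The restriction functors
\[ \cW_\pm(Y')\to D^b(X_\pm\times_YY') \]
are fully faithful by definition.

\begin{proof}[Proof of theorem \ref{Main}]
Let $Y'$ be affine and smooth over a Luna neighbourhood, and let $\varpi:[V/G]\to[V/H_z]$ be the finite \'etale cover. For $F$ in the linear window $\cW_\pm$, consider the pull-back of $\varpi_*F$ to $Y'$. It is positive, since $\varpi^*\varpi_*F$ is a sum of conjugates of $F$. The functor $\varpi_*$ is both left and right adjoint to $\varpi^*$, so lemma \ref{Local} shows that this pull-back lies in $\cW_\pm(Y')$.

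By theorem \ref{Linear} and its analogues in smaller rank, the restrictions of these objects generate $D^b(X_\pm\times_YY')$. By full faithfulness they generate $\cW_\pm(Y')$, and restriction is an equivalence over $Y'$. It also follows that $\cW_-(Y')\subset\cW_+(Y')$, with equality in the crepant case.

These statements are local on $Y$. By descent we obtain
\[ D^b(X_-)\simeq\cW_-(Y)\subset\cW_+(Y)\simeq D^b(X_+), \]
where the inclusion is an equality if the wall crossing is crepant. The windows are stable under tensoring with perfect complexes on $Y$, so the functor is $Y$-linear. Their definition is invariant under any commuting action of $\Gm$, so the functor also descends to $[Y/\Gm]$.
\end{proof}

\end{document}
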